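# TAIL ACCURACY OF THE GENERALIZED BOOTSTRAP FOR ESTIMATING EQUATIONS

Claude

*Autonomous unpublished manuscript*

We determine how small an error probability the generalized bootstrap can deliver, and which weights deliver it. With exponential weights, a percentile confidence limit of nominal error $\alpha$ has actual error $\alpha(1+o(1))$ whenever $\log(1/\alpha)=o(\min(n/p^2,\,n^{1-2/q}))$. Here $p$ is the number of parameters and $q$ is the number of finite moments. No Studentization, bias correction or truncation is used, and the same result holds for empirical likelihood. For bounded martingale estimating equations of a uniformly ergodic Markov chain, the range is $\log(1/\alpha)=o(n)$. Other weights and the bootstrap-$t$ break down earlier, and the restrictions involving $p$ and $q$ are both sharp.

**1. Introduction.** Many estimators are roots of an equation

$$\sum_{i=1}^n\phi_i(\beta)=0,\qquad \beta\in\mathbb R^p,\tag{1.1}$$

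in which the random functions $\phi_i$ have mean zero at the true value $\beta_0$. The generalized bootstrap (GBS) of Chatterjee and Bose (2005) draws weights $w=(w_1,\dots,w_n)$ independently of the data and finds the root $\hat\beta(w)$ of

$$\sum_{i=1}^n w_i\phi_i(\beta)=0.\tag{1.2}$$

Those authors proved consistency for a large class of weights, allowing martingale differences and increasing $p$. They left open how the different schemes compare. They also observed that accuracy beyond the first order calls for Studentization and a bias correction.

Consistency says that the error probability of a confidence limit is $\alpha+o(1)$. This is uninformative when $\alpha$ is itself small, as it is when many hypotheses are tested together. For a lower limit $\hat\theta_\alpha$ of a real parameter $\theta$, what is needed is

$$P[\hat\theta_\alpha>\theta]/\alpha\to1\qquad\text{as } n\to\infty \text{ and } \alpha=\alpha_n\to0.\tag{1.3}$$

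For a mean, normal calibration of the $t$ statistic gives (1.3) when $\log(1/\alpha)=o(n^{1/3})$ [Jing, Shao and Wang (2003)]. The bootstrap-$t$ reaches $o(n^{1/2})$ for light tails [Fan, Hall and Yao (2007)], and a truncated version does so under six moments [Liu and Shao (2014)]. For nonlinear Studentized statistics and for martingales, the normal approximations known to us do not go beyond $n^{1/3}$ [Shao and Zhou (2016), Fan, Grama, Liu and Shao (2019)].

The objective of this paper is to find the largest range in which (1.3) can hold, and a scheme that attains it. The scheme turns out to be the plain percentile method with exponential weights, that is, the Bayesian bootstrap of Rubin (1981) and Newton and Raftery (1994). This is somewhat unexpected, since as an estimate of the sampling distribution that scheme has the wrong skewness [Weng (1989)].

The reason is a cancellation. Let $\psi_i$ be the influence of the $i$th observation on the estimate of $\theta$. The rare samples on which the limit fails look as if their law had been multiplied by $\prod(1+t\psi_i)$. On such a sample, the rare weights that determine the limit are exponential with means $1/(1+t\psi_i)$. Under both changes of law the weighted data are again centered at the true distribution, so a linearization at $\beta_0$ suffices even far in the tail.

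Section 2 gives the conditions and examples. In Section 3.1 we prove a nonasymptotic bound on the relative error in (1.3) for independent observations, with nuisance parameters, increasing dimension and finitely many moments. In Section 3.2 we treat martingale estimating equations, still with i.i.d. weights and without blocks. Section 3.3 compares schemes: weights whose $k$th moment is the first to differ from $k!$ fail beyond $\log(1/\alpha)=n^{1-2/k}$. Section 3.4 shows that the moment and dimension restrictions cannot be relaxed.

Our positive results also hold for the profile empirical likelihood of Owen (1988) and Qin and Lawless (1994), which requires no simulation. Its connection with exponential weights is known on the logarithmic scale [Barbe and Bertail (1995), Ganesh and O'Connell (2000)], as is its large deviation optimality [Kitamura (2001)]. Such results determine an error probability only up to a factor $e^{o(n)}$. Belomestny et al. (2023) give finer bounds for Dirichlet weighted sums with the data held fixed. The use of $\prod(1+t\psi_i)$ as a likelihood ratio, including for martingales, is the dual likelihood of Mykland (1995). Combining a change of measure with a concentration bound for the remainder is the method of Shao and Zhou (2016).

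The closest result concerns the mean of bounded independent variables. Vlassis and Thomas (2026) proved the conjecture of Gaffke (2005) that Dirichlet weights, with one extra observation at the end of the range, give a valid limit at every level. Ming et al. (2026) study its efficiency. We therefore claim no novelty for a bounded mean. Our proofs do not use these results.

**2. Confidence limits: conditions and examples.** The parameter of interest is $\theta=\nu^T\beta_0$ with $\|\nu\|=1$, and $\hat\theta(w)=\nu^T\hat\beta(w)$. Everything, including $p$, may depend on $n$. We discuss lower limits only; upper limits follow on replacing $\nu$ by $-\nu$.

2.1. *The two limits.* Let $\varphi$ and $\Phi$ be the standard normal density and distribution function, and let $\bar\Phi=1-\Phi$. Throughout, $0<\alpha\le1/4$ and $z=\bar\Phi^{-1}(\alpha)$. Thus

$$z>2/3,\qquad z^2\asymp\log(1/\alpha),\qquad \alpha\asymp z^{-1}e^{-z^2/2}.$$

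Except in Section 3.3, $\mathbf P_B$ denotes probability given the data when the $w_i$ are i.i.d. Exponential(1). Put $\iota(u)=u-1-\log u$ and $\mathcal I(w)=\sum\iota(w_i)$. For a function $D:(0,\infty)^n\to[-\infty,\infty]$, the symbol $D_\alpha$ stands for either of

$$\inf\{u:\mathbf P_B[D(w)\le u]>\alpha\}\qquad\text{and}\qquad\inf\{D(w):\mathcal I(w)\le z^2/2\}.\tag{2.1}$$

*Every statement about $D_\alpha$ or $\hat\theta_\alpha$ is made for both choices.* For $D=\hat\theta$, the first is the percentile limit. The second is the lower end of the profile empirical likelihood interval, because (1.2) is unchanged by rescaling $w$ and $\mathcal I$ is smallest along each ray when $\sum w_i=n$. Both are measurable once the probability space is completed.

The bootstrap p-value for the true value $\theta$ is $U=\mathbf P_B[\hat\theta(w)\le\theta]$. For the percentile limit,

$$\{\hat\theta_\alpha>\theta\}\subset\{U\le\alpha\}\subset\{\hat\theta_\alpha\ge\theta\}.$$

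2.2. *Conditions on the estimating functions.* Fix a constant $K\ge2$. Each $\phi_i(\beta)$ is continuously differentiable on the ball $\mathcal B=\{\|\beta-\beta_0\|\le1/K\}$, with Jacobian $\phi_{1i}(\beta)$. An omitted argument means $\beta=\beta_0$.

If (1.2) has roots in $\mathcal B$, then $\hat\beta(w)$ is a measurable choice of one nearest to $\beta_0$. Otherwise it is arbitrary. When the roots form a convex set, as in convex $M$-estimation, any root may be used, since the proofs only refer to weights for which there is an isolated root.

Let

$$A=n^{-1}\sum E\phi_{1i},\qquad b=-(A^T)^{-1}\nu,\qquad \psi_i=b^T\phi_i.$$

SM (Smoothness): There are nonnegative definite random matrices $H_i$ such that, for $\beta_0+h\in\mathcal B$ and all $u,v\in\mathbb R^p$,

$$|u^T(\phi_{1i}(\beta_0+h)-\phi_{1i})v|\le p^{1/2}\|h\|\,(u^TH_iu+v^TH_iv),\tag{2.2}$$

$$|b^T(\phi_{1i}(\beta_0+h)-\phi_{1i})h|\le h^TH_ih.\tag{2.3}$$

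Listing matrices entry by entry, form the Euclidean vector $g_i$ and the envelope $F_i$:

$$g_i=(p^{-1/2}\phi_i,\ p^{-1/2}\phi_{1i}^Tb,\ p^{-1}\phi_{1i},\ p^{-1}H_i),\qquad F_i=|\psi_i|+\|g_i\|.\tag{2.4}$$

The powers of $p$ make $F_i$ of order one in regression problems. Elsewhere, the norm of a matrix is its operator norm.

IM (Independence and moments): The pairs $(\phi_i(\cdot),H_i)$ are independent, $E\phi_i=0$, and

$$\|A^{-1}\|\le K,\qquad \Big\|n^{-1}\sum EH_i\Big\|\le K,\qquad \sum E\psi_i^2\ge n/K,\qquad \sum EF_i^2\le Kn.\tag{2.5}$$

2.3. *Examples.*

EXAMPLE 2.1. *Mean*: For $\phi_i(\beta)=Z_i-\beta$, take $H_i=0$. Then $F_i\le2|Z_i-\beta_0|+2$.

EXAMPLE 2.2. *Regression*: Let $\phi_i(\beta)=\mathbf x_i\,\rho(y_i,\mathbf x_i^T\beta)$, where the first two derivatives of $\rho$ in its second argument are bounded. This covers least squares, logistic regression and smooth robust regression. Put $\chi_i=1+p^{-1/2}\|\mathbf x_i\|+|b^T\mathbf x_i|$. Then SM holds with $H_i$ a multiple of $\chi_i\mathbf x_i\mathbf x_i^T$, and $F_i$ is at most a multiple of $\chi_i|\rho(y_i,\mathbf x_i^T\beta_0)|+\chi_i^3$. The errors may be skewed and heteroscedastic. For i.i.d. data the model need not be correct.

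EXAMPLE 2.3. *Binary time series*: Let $Y_i$ follow a logistic regression on a fixed number of its own lagged values. The scores are bounded martingale differences and the vector of lags is a uniformly ergodic Markov chain. This case is covered by Section 3.2.

**3. Main results.** The letters $c$ and $C$ denote small and large positive constants that may change from line to line. In Sections 3.1 and 3.2 they depend only on $K$, as do the constants implied by $O(\cdot)$ and $\asymp$. For a truncation level $M$, which appears only in the analysis, put

$$N=\frac{n^{1/2}}M,\qquad \varepsilon=\frac zN=\frac{Mz}{n^{1/2}},\qquad \tau=\frac1{M^2}\sum_{i=1}^nE[F_i^2;\,F_i>M].\tag{3.1}$$

3.1. *Independent observations.*

THEOREM 3.1. *Assume SM and IM. For every $M\ge p$ with $\varepsilon+\tau\le c$,*

$$\left|\frac{P[\hat\theta_\alpha>\theta]}\alpha-1\right|\le C(\varepsilon+\tau).\tag{3.2}$$

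*The same bound holds for the events $\{\hat\theta_\alpha\ge\theta\}$ and $\{U\le\alpha\}$. If in addition $F_i\le M$ for all $i$, then*

$$P[\hat\theta_\alpha-CM/n\ge\theta]<\alpha<P[\hat\theta_\alpha+CM/n>\theta].\tag{3.3}$$

COROLLARY 3.1. *Assume SM and IM.*

(a) *If $\sum EF_i^q=O(n)$ for some $q>2$, then* (1.3) *holds uniformly over $\alpha_n\le\alpha\le1/4$ whenever*

$$\log(1/\alpha_n)=o(\min(n/p^2,\ n^{1-2/q})).$$

(b) *If the $F_i$ are uniformly bounded, then it holds whenever $\log(1/\alpha_n)=o(n/p^2)$, with relative error $O(pz/n^{1/2})$.*

PROOF. In (a), $\tau=O(nM^{-q})$, and we choose $M$ with $\max(p,n^{1/q})\ll M\ll\{n/\log(1/\alpha_n)\}^{1/2}$. In (b), take $M$ to be a multiple of $p$. □

REMARK 1. For fixed $\alpha$, the requirement $\varepsilon+\tau\to0$ amounts to $p^2=o(n)$ and Lindeberg's condition. Theorem 3.1 says that the same conditions suffice at every level once the scale $n^{1/2}$ is replaced by $n^{1/2}/z$. In the bounded case, (3.3) says that a shift of order $p/n$ makes the limit valid in finite samples. The shift is the same for all $z\le cn^{1/2}/p$.

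REMARK 2. Suppose that $m\ge2$ point hypotheses are tested at a fixed overall level $\gamma\le1/4$. Suppose that the $m_0$ true ones satisfy the conditions uniformly, and that $\log m$ is in the range of Corollary 3.1. Then Bonferroni's rule has familywise error at most $\gamma(1+o(1))$ under any dependence.

If the p-values $U_j$ are independent, the rule of Benjamini and Hochberg (1995) has false discovery rate $(m_0/m)\gamma(1+o(1))$. Indeed, that rate is the sum over true $j$ of $\sum_r r^{-1}P[U_j\le r\gamma/m]\,P[R_j=r]$, where $R_j$ is the number of rejections when $U_j$ is set to zero.

The proof of Theorem 3.1 rests on four lemmas. For a vector $\bar g$, write

$$S(w)=\sum w_i\psi_i,\qquad G(w)=\sum w_ig_i-\bar g.$$

We say that a function $D$ satisfies LIN($M$) if

$$|D(w)-S(w)|\le M\{1+\|G(w)\|^2/n\}\qquad\text{whenever }\|G(w)\|\le n/M.\tag{3.4}$$

The estimating equation enters only through this property.

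LEMMA 3.1. *Let $A$ and $\bar H$ be any matrices with $\|A^{-1}\|\le K$ and $\|\bar H\|\le K$. Define $b$, $\psi_i$ and $g_i$ from this $A$, and assume SM. Then $D(w)=n(\hat\theta(w)-\theta)$ satisfies* LIN($M$) *for all $M\ge Cp$, with*

$$\bar g=n(0,\ p^{-1/2}A^Tb,\ p^{-1}A,\ p^{-1}\bar H).$$

PROOF. Let $r=\|G(w)\|/n\le1/(Cp)$ and $\Psi(\beta)=n^{-1}\sum w_i\phi_i(\beta)$. Then

$$\|\Psi(\beta_0)\|\le p^{1/2}r,\qquad \|(\Psi'(\beta_0)-A)^Tb\|\le p^{1/2}r,\qquad \|\Psi'(\beta_0)-A\|\le pr,$$

and $\|n^{-1}\sum w_iH_i\|\le K+1$. By (2.2), $\|\Psi'(\beta)-A\|\le1/(2K)$ on the ball of radius $cp^{-1/2}$ about $\beta_0$. On this ball the map $\beta\mapsto\beta-A^{-1}\Psi(\beta)$ has Lipschitz constant at most $1/2$. It moves $\beta_0$ by at most $Kp^{1/2}r$, which is less than half the radius.

Hence the ball contains exactly one root, $\hat\beta(w)=\beta_0+h$, and $\|h\|\le2Kp^{1/2}r$. Expanding $b^T\Psi(\beta_0+h)=0$ and using (2.3) and $b^TA=-\nu^T$, we get

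$$|\nu^Th-S(w)/n|\le p^{1/2}r\|h\|+(K+1)\|h\|^2\le Cpr^2.\qquad\square$$

*In the rest of this section we assume $\varepsilon\le c$.* In particular, $N$ is large.

Let $W$ be a random variable and $\Gamma$ a random vector. We call the pair *regular* with constant $K$ if

$$\sup_u|P[W\le u]-\Phi(u)|\le K/N,\tag{3.5}$$

$$Ee^{-sW}\le Ke^{Ks^2}\qquad\text{for }0\le s\le N/K,\tag{3.6}$$

$$P[W\in I,\ \|\Gamma\|\ge r]\le K\min(1,|I|+1/N)\,e^{-r^2/K}\tag{3.7}$$

for all intervals $I$ and all $0\le r\le N$.

LEMMA 3.2. *Let $(\xi_i,\gamma_i)$ be independent with mean zero, and put $W=\sum\xi_i$ and $\Gamma=\sum\gamma_i$. If $EW^2=1$ and*

$$\sum E(|\xi_i|+\|\gamma_i\|)^k\le k!\,K^kN^{2-k}\qquad\text{for all }k\ge2,\tag{3.8}$$

*then $(W,\Gamma)$ is regular with constant $C$.*

PROOF. The Berry–Esseen theorem gives (3.5), and expanding the exponential gives (3.6).

We use Bernstein's inequality in Hilbert space [Pinelis (1994), Theorem 3.3]. It states that if $\sum E\|\gamma_i\|^k\le k!\,a_1a_2^{k-2}/2$ for all $k\ge2$, then

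$$P\Big[\Big\|\sum\gamma_i\Big\|\ge r\Big]\le2\exp\{-r^2/(2a_1+2a_2r)\}.$$

Since $E\xi_i^2\le(C/N)^{2/3}\le1/3$, the indices can be split into two groups, each carrying at least $1/3$ of the variance of $W$. Write $\Gamma=\Gamma_1+\Gamma_2$ accordingly. If $\|\Gamma\|\ge r$, then $\|\Gamma_j\|\ge r/2$ for some $j$, and this has probability at most $2e^{-cr^2}$ when $r\le N$. Given the variables in group $j$, the Berry–Esseen theorem for the other group bounds the probability of $\{W\in I\}$ by $C(|I|+1/N)$. This proves (3.7). □

The next lemma is used twice, once for the weights and once for the data.

LEMMA 3.3. *Let $(W,\Gamma)$ be regular with constant $K$, and let $|\lambda/z-1|\le K\varepsilon$. Let $V$ be an extended real random variable such that*

$$|V-W|\le K(1+\|\Gamma\|^2)/N\qquad\text{on }\{\|\Gamma\|\le N/K\}.$$

*Put $T(a)=E[e^{-z^2/2-\lambda W};\,V\ge a]$. Then*

$$|T(a)-\bar\Phi(z+a)|\le C\varepsilon\alpha\qquad\text{for }|a|\le1/z,\tag{3.9}$$

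$$T(-a)\le C\alpha e^{2za}\qquad\text{for }a\ge0.\tag{3.10}$$

*In particular, $T(C/N)<\alpha<T(-C/N)$. The same holds with $V>a$ in place of $V\ge a$.*

PROOF. The indicator of $\{V\ge a\}$, or of $\{V>a\}$, can differ from that of $\{W>a\}$ only in two cases. Either $\|\Gamma\|>N/K$, or for some integer $1\le j\le N+1$,

$$j-1\le\|\Gamma\|<j\qquad\text{and}\qquad|W-a|\le2Kj^2/N.$$

Note that $\lambda\le2z=2\varepsilon N$. By the Cauchy–Schwarz inequality, (3.6) and (3.7), the first event contributes at most $C\exp(C\varepsilon^2N^2-N^2/(2K^3))\le C/N$ to $Ee^{-\lambda W}$. By (3.7), the others contribute at most

$$\frac CN\,e^{-\lambda a}\sum_{j\ge1}j^2\exp\{4K\varepsilon j^2-(j-1)^2/K\}\le\frac CN\,e^{-\lambda a}.$$

The function $u\mapsto e^{-\lambda u}1\{u>a\}$ has total variation $2e^{-\lambda a}$. So (3.5) gives, for every real $a$,

$$e^{z^2/2}T(a)=\int_a^\infty e^{-\lambda u}\varphi(u)\,du+O\Big(\frac{1+e^{-\lambda a}}N\Big).$$

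The integral is at most $e^{-\lambda a}/\lambda$, which proves (3.10).

For $|a|\le1/z$, the derivative of the integral in $\lambda\in[z/2,2z]$ is $O(z^{-2})$. Replacing $\lambda$ by $z$ therefore changes it by $O(\varepsilon/z)=O(1/N)$ and turns it into $e^{z^2/2}\bar\Phi(z+a)$. Since $e^{-z^2/2}/N\asymp\varepsilon\alpha$, we get (3.9). The strict inequalities follow because $|\bar\Phi(z+a)-\alpha|\ge c|a|z\alpha$ for $|a|\le1/z$. □

For $0\le t\le1/(2M)$ and $|\psi_i|\le M$, define

$$w_i^t=\frac1{1+t\psi_i},\qquad L(t)=\sum\log(1+t\psi_i),\qquad \Lambda(t)=\mathcal I(w^t)=L(t)-tS(w^t).$$

The following lemma expresses both limits through $L(t)$. The data are held fixed in it.

LEMMA 3.4. *Let $D$ satisfy* LIN($M$). *Suppose that $F_i\le M$, $\sum F_i^2\le Kn$ and $1/K\le tn^{1/2}/z\le K$. Suppose also that, for some $1\le\zeta\le cN$,*

$$\|G(w^t)\|\le\zeta n^{1/2}\qquad\text{and}\qquad|\Lambda(t)-z^2/2|\le\zeta z^2/N.\tag{3.11}$$

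*Then*

$$\Big|D_\alpha-\frac{L(t)-z^2/2}t\Big|\le CM\zeta^2.\tag{3.12}$$

PROOF. We have $\Lambda(0)=0$ and $\Lambda'(r)=r\sum\psi_i^2/(1+r\psi_i)^2$. Thus $\Lambda(r)=\frac12r^2\sum\psi_i^2\,(1+O(rM))$. Since $\Lambda(t)\ge z^2/4$, it follows that $\sum\psi_i^2\asymp n$. So there is $\hat t\asymp z/n^{1/2}$ with $\Lambda(\hat t)=z^2/2$, and by (3.11),

$$|\hat t-t|\le C\varepsilon\zeta/n^{1/2}.$$

Put $\hat w=w^{\hat t}$ and $\hat S=S(\hat w)$. The function $r\mapsto(L(r)-z^2/2)/r$ equals $\hat S$ at $\hat t$ and has derivative $(z^2/2-\Lambda(r))/r^2$. Therefore

$$\Big|\hat S-\frac{L(t)-z^2/2}t\Big|\le C\,\frac{\zeta n}N\,|\hat t-t|\le CM\zeta^2.$$

It remains to prove that $|D_\alpha-\hat S|\le CM\zeta^2$. Note that

$$\|G(\hat w)\|\le\|G(w^t)\|+4|\hat t-t|\sum F_i^2\le2\zeta n^{1/2}.$$

Write an arbitrary weight vector as $w_i=e_i\hat w_i$. Put $s^2=\sum\hat w_i^2\psi_i^2\asymp n$, $\lambda=\hat ts$, and

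$$W=-s^{-1}\sum(e_i-1)\hat w_i\psi_i,\qquad \Gamma=n^{-1/2}\sum(e_i-1)\hat w_ig_i.$$

Then $\lambda=z(1+O(\varepsilon))$ and $S(w)=\hat S-sW$. By (3.4),

$$|D(w)-\hat S+sW|\le9M\zeta^2+2M\|\Gamma\|^2\qquad\text{if }\|\Gamma\|\le N/2.\tag{3.13}$$

*The percentile limit.* Let $\tilde P$ be the law under which the $e_i$ are i.i.d. Exponential(1). Then

$$\frac{d\mathbf P_B}{d\tilde P}=\exp\{-L(\hat t)+\hat tS(w)\}=\exp(-z^2/2-\lambda W).$$

Under $\tilde P$ the $k$th absolute moment of $e_i-1$ is at most $k!$, and $\sum F_i^k\le KnM^{k-2}$. So (3.8) holds, with a new constant, and $(W,\Gamma)$ is regular.

Let $V^\pm=W\pm2M\|\Gamma\|^2/s$ if $\|\Gamma\|\le N/2$, and $V^\pm=\pm\infty$ otherwise. For all $w$,

$$\hat S-sV^+-9M\zeta^2\le D(w)\le\hat S-sV^-+9M\zeta^2.$$

Lemma 3.3 gives $\mathbf P_B[V^+\ge C/N]<\alpha<\mathbf P_B[V^-\ge-C/N]$. Hence $|D_\alpha-\hat S|\le9M\zeta^2+Cs/N\le CM\zeta^2$.

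*The empirical likelihood limit.* The vector $\hat w$ is feasible in (2.1), so $D_\alpha\le\hat S+9M\zeta^2$. Direct calculation gives

$$\mathcal I(w)=\mathcal I(e)+z^2/2+\lambda W.$$

Thus $w$ is feasible exactly when $\mathcal I(e)\le-\lambda W$. From $|u-1|\le(2\iota(u))^{1/2}+2\iota(u)$ we get

$$|W|+\|\Gamma\|\le C\{\mathcal I(e)^{1/2}+\mathcal I(e)/N\}.$$

For feasible $w$ this yields first $\mathcal I(e)\le Cz^2$, and then $\|\Gamma\|\le C\mathcal I(e)^{1/2}\le N/2$. Now (3.13) and $M\hat t=O(\varepsilon)$ give

$$D(w)\ge\hat S+\mathcal I(e)/\hat t-CM\mathcal I(e)-9M\zeta^2\ge\hat S-9M\zeta^2.\qquad\square$$

We can now treat bounded variables. Small nonzero means are allowed, because truncation will create them.

PROPOSITION 3.1. *Let $(\psi_i,g_i)$ be independent pairs with $F_i=|\psi_i|+\|g_i\|\le M$, and suppose that*

$$\sum|E\psi_i|\le M,\qquad \sum E\psi_i^2\ge n/K,\qquad \sum EF_i^2\le Kn.$$

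*Let $D$ satisfy* LIN($M$) *with $\bar g=\sum Eg_i$. Then $P[D_\alpha\ge0]$ and $P[D_\alpha>0]$ both equal $\alpha(1+O(\varepsilon))$. Moreover, $P[D_\alpha\ge CM]<\alpha<P[D_\alpha>-CM]$, and*

$$P[D_\alpha\ge-u]\le C\alpha\exp(Czu/n^{1/2})\qquad\text{for }u\ge0.\tag{3.14}$$

PROOF. Put $\mu_i=E\psi_i$, $v^2=\sum E\psi_i^2$ and $\ell_i=\log(1+t\psi_i)$. Define $Q$ by

$$\frac{dQ}{dP}=\prod_{i=1}^n\frac{1+t\psi_i}{1+t\mu_i}.$$

The pairs remain independent under $Q$. The quantity

$$E_QL(t)=\tfrac12t^2v^2(1+O(tM))+O(tM)$$

is continuous in $t$. So we can fix $t=(z/v)(1+O(\varepsilon))$ such that $E_QL(t)=z^2/2$.

We have $\sum E_Q\ell_i^2=z^2(1+O(\varepsilon))$ and $\sum(E_Q\ell_i)^2\le C\varepsilon\sum|E_Q\ell_i|\le C\varepsilon z^2$. Hence the standard deviation of $L(t)$ under $Q$ is $\lambda=z(1+O(\varepsilon))$. Put

$$W=\frac{L(t)-z^2/2}\lambda,\qquad h_i=\Big(w_i^tg_i,\ \frac{\iota(w_i^t)}{Mt^2},\ \frac{F_i^2}M\Big),\qquad \Gamma=n^{-1/2}\sum(h_i-E_Qh_i).\tag{3.15}$$

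Since $\|h_i\|\le CF_i$ and $|\ell_i|/\lambda\le CF_i/n^{1/2}$, Lemma 3.2 shows that $(W,\Gamma)$ is regular under $Q$.

The cancellation described in the introduction now appears:

$$E_Q[w_i^tg_i]=\frac{Eg_i}{1+t\mu_i},\qquad E_Q[w_i^t\psi_i]=\frac{\mu_i}{1+t\mu_i}.$$

It gives $\|E_QG(w^t)\|\le2tM^2\le n^{1/2}$ and $E_Q\Lambda(t)=z^2/2+O(\varepsilon)$. The first two components of $\Gamma$ therefore yield (3.11) with $\zeta=C(1+\|\Gamma\|)$. On $\{\|\Gamma\|\le cN\}$, the third yields $\sum F_i^2\le Cn$. Lemma 3.4 applies on this event, and $V=tD_\alpha/\lambda$ satisfies there

$$|V-W|\le C(1+\|\Gamma\|^2)/N.$$

Finally, $dP/dQ=e^{-z^2/2-\lambda W}\prod(1+t\mu_i)$, and the product is a constant equal to $1+O(\varepsilon)$. Since $t/\lambda\asymp n^{-1/2}$, all the assertions follow from (3.9) and (3.10). □

PROOF OF THEOREM 3.1. Replacing $M$ by $CM$ can only lower $\tau$. So by Lemma 3.1 we may assume that $D=n(\hat\theta-\theta)$ satisfies LIN($M$) with $\bar g=\sum Eg_i$. Then (3.3) is contained in Proposition 3.1.

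Let $J=\{i:F_i>M\}$ and $k=|J|$. Let $P'$ and $E'$ refer to conditioning on $J$ and on the observations indexed by $J$. Put $(\psi_i',g_i')=(\psi_i,g_i)$ for $i\notin J$, and $(\psi_i',g_i')=(0,0)$ for $i\in J$. Under $P'$ these pairs are independent, with envelopes $F_i'\le M$.

We have $\sum P[F_i>M]\le\tau$ and $\sum E[F_i;F_i>M]\le M\tau$. Consequently,

$$\sum|E'\psi_i'|\le2M\tau\le M,\qquad \sum E'\psi_i'^2\ge n/K-(k+\tau)M^2,$$

$$\sum E'F_i'^2\le2Kn,\qquad \Big\|\sum(Eg_i-E'g_i')\Big\|\le(k+1)M.$$

If $k\le z^2$, then $kM^2\le\varepsilon^2n$. In that case the primed pairs satisfy the conditions of Proposition 3.1 with constant $2K$. Put $S'(w)=\sum w_i\psi_i'$ and $G'(w)=\sum(w_ig_i'-E'g_i')$.

When $J$ is empty, $D$ satisfies LIN($2M$) with respect to $S'$ and $G'$. So $P'[D_\alpha\ge0]$ and $P'[D_\alpha>0]$ equal $\alpha(1+O(\varepsilon))$. Since $P[J=\varnothing]\ge1-\tau$, it only remains to show that

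$$P[D_\alpha\ge0,\ J\ne\varnothing]\le C\alpha\tau.\tag{3.16}$$

The idea is to give small weights to the large observations. Let $k\ge1$ and $\omega=\prod_{i\in J}(2F_i/M)\ge2^k$. We claim that

$$P'[D_\alpha\ge0]\le C\alpha\,2^k\omega^2.\tag{3.17}$$

If $z^2-2\log\omega<1$, then $\alpha\omega^2\ge c$ and the claim is trivial. Otherwise put $z'=(z^2-2\log\omega)^{1/2}\ge1$ and $\alpha'=\bar\Phi(z')$, and note that $k\le z^2$. On $(0,\infty)$ the ratio $\bar\Phi(u)/\varphi(u)$ decreases and $u\bar\Phi(u)/\varphi(u)$ increases. Hence

$$\omega\alpha\le\alpha'\le\omega\alpha z/z'\le\omega\alpha(1+2\log\omega)^{1/2}\le\omega^2\alpha.$$

Define $D'(w)=S'(w)+2M\|G'(w)\|^2/n$ if $\|G'(w)\|\le n/(2M)$, and $D'(w)=\infty$ otherwise. This function satisfies LIN($2M$) for the primed pairs and does not involve the weights indexed by $J$.

Let $\mathcal W=\{w: w_i\le M/F_i\text{ for all }i\in J\}$. On $\mathcal W$ we have $|S-S'|\le kM$ and $\|G-G'\|\le3kM$. As $6k\le N^2$, (3.4) gives

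$$D(w)\le D'(w)+5kM\qquad\text{for }w\in\mathcal W.$$

Under $\mathbf P_B$, the event $\mathcal W$ is independent of $D'$ and has probability $\prod_{i\in J}(1-e^{-M/F_i})\ge1/\omega$. Also, resetting $w_i=M/F_i$ for $i\in J$ raises $\mathcal I(w)$ by at most $\log\omega$. So for both limits in (2.1),

$$D_\alpha\le D'_{\alpha'}+5kM.$$

By (3.14), $P'[D_\alpha\ge0]\le C\alpha'e^{C\varepsilon k}$, which proves (3.17).

Taking expectations in (3.17) and summing over nonempty $J$, we bound the left side of (3.16) by

$$C\alpha\Big\{\prod_{i=1}^n\big(1+8M^{-2}E[F_i^2;F_i>M]\big)-1\Big\}\le C\alpha(e^{8\tau}-1)\le C\alpha\tau.\qquad\square$$

3.2. *Martingale estimating equations.* The product $\prod(1+t\psi_i)$ is still a likelihood ratio when the $\psi_i$ are martingale differences. This lets us keep the weights, and the limits (2.1), exactly as they are.

*Assumptions for Section* 3.2. Let $X_0,X_1,\dots$ be a Markov chain with transition kernel $P(x,dy)$ and any initial law. Assume that for some integer $m\le K$,

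$$\sup_{x,x',B}|P^m(x,B)-P^m(x',B)|\le1/2.\tag{3.18}$$

Let $p\le K$ and $\phi_i(\beta)=\phi(X_{i-1},X_i,\beta)$, where $\int\phi(x,y,\beta_0)P(x,dy)=0$ for every $x$. Assume that $\|\phi_i\|\le K$, $\|\phi_{1i}\|\le K$ and $\|\phi_{1i}(\beta)-\phi_{1i}\|\le K\|\beta-\beta_0\|$ on $\mathcal B$. With expectations taken for the stationary chain, put $A=E\phi_{1i}$ and $\sigma^2=E(\nu^TA^{-1}\phi_i)^2$. Assume that $\|A^{-1}\|\le K$ and $\sigma^2\ge1/K$.

THEOREM 3.2. *Under these assumptions, if $z\le cn^{1/2}$, then*

$$\left|\frac{P[\hat\theta_\alpha>\theta]}\alpha-1\right|\le\frac{Cz}{n^{1/2}}.$$

*The same bound holds for $\{\hat\theta_\alpha\ge\theta\}$ and $\{U\le\alpha\}$, and* (3.3) *holds with $M=1$. In particular,* (1.3) *holds whenever $\log(1/\alpha)=o(n)$.*

PROOF. The change of measure now alters the invariant law, and with it the matrix $A$. We therefore choose the influence function by a fixed point argument.

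For $\|v\|\le c$, let

$$P_v(x,dy)=\{1+v^T\phi(x,y,\beta_0)\}P(x,dy).$$

This is a transition kernel, and it satisfies (3.18) with $3/4$ in place of $1/2$. Its invariant law $\pi_v$ satisfies $\|\pi_v-\pi_{v'}\|\le\frac34\|\pi_v-\pi_{v'}\|+C\|v-v'\|$ in total variation. Hence

$$A_v=\iint\frac{\partial\phi}{\partial\beta}(x,y,\beta_0)\,P(x,dy)\,\pi_v(dx)$$

is Lipschitz in $v$. For $0\le t\le c$, the map $b\mapsto-(A_{tb}^T)^{-1}\nu$ is a contraction of $\{\|b\|\le2K\}$. Its fixed point $b_t$ is continuous in $t$, and $b_t=b_0+O(t)$.

Apply Lemma 3.1 with the matrix $A_{tb_t}$ and with $H_i=\bar H=2K^2I$. Then $\psi_i=b_t^T\phi_i$, and both LIN($M$) and $F_i\le M$ hold with $M=C$. Thus $N\asymp n^{1/2}$.

Let $Q$ be the law of the chain with kernel $P_{tb_t}$ and the original initial law, so that $dQ/dP=e^{L(t)}$. Let $E_*$ refer to the stationary version of $Q$. By construction $nE_*[w_i^tg_i]=\bar g$, and the $w_i^t\psi_i$ are martingale differences under $Q$.

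With $\ell_i=\log(1+t\psi_i)$, the quantity $nE_*\ell_i=\frac12nt^2\sigma^2(1+O(t))$ is continuous in $t$. Fix $t\asymp z/n^{1/2}$ so that it equals $z^2/2$. Then also $nE_*\iota(w_i^t)=z^2/2$. Put $f_i=(\ell_i-E_*\ell_i)/t$, let $\sigma_f^2$ be the asymptotic variance of $n^{-1/2}\sum f_i$ under $Q$, and let $\lambda=tn^{1/2}\sigma_f$.

Define $W$ and $\Gamma$ by (3.15) with $E_*$ in place of $E_Q$. Then (3.11) holds with $\zeta=C(1+\|\Gamma\|)$. The proof of Proposition 3.1 can now be completed as before, provided that $\lambda=z(1+O(t))$ and that $(W,\Gamma)$ is regular under $Q$. We verify these two facts.

Let $h(x,y)$ be bounded with stationary mean zero. By (3.18) for $P_{tb_t}$, the function $\tilde h(x)=\sum_{i\ge1}E_Q[h(X_{i-1},X_i)\mid X_0=x]$ is bounded by $C\sup\|h\|$. The variables

$$d_i=h(X_{i-1},X_i)+\tilde h(X_i)-\tilde h(X_{i-1})$$

are martingale differences. Applying this to $f_i-w_i^t\psi_i=O(t)$ gives $\sigma_f=\sigma+O(t)$, and so $\lambda=z(1+O(t))$.

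For martingale differences in a Hilbert space with $\|d_i\|\le a$, we have $P[\|\sum_{i\le n}d_i\|\ge r]\le2\exp\{-r^2/(2na^2)\}$ [Pinelis (1994), Theorem 3.5]. Let $\Gamma_1$ and $\Gamma_2$ be the contributions to $\Gamma$ of the first and second halves of the sample. It follows that $|W|$, $\|\Gamma_1\|$ and $\|\Gamma_2\|$ have tails at most $Ce^{-cr^2}$, whatever the state at which the relevant sum starts. This gives (3.6), and also (3.7) when $|I|\ge1$.

For the rest we use the method of Nagaev (1961); see also Hennion and Hervé (2001). On bounded functions define $R_u\eta(x)=E_Q[e^{\mathrm iuf_1}\eta(X_1)\mid X_0=x]$. We have $\|R_0^k-\Pi_0\|\le C(1-c)^k$, where $\Pi_0$ is integration against the invariant law. Also, $R_u$ is entire in $u$, with $\|R_u-R_0\|\le C|u|$ for complex $|u|\le1$. Perturbation of the simple eigenvalue $1$ gives, for $|u|\le c$,

$$R_u^k=\rho(u)^k\Pi_u+\Delta_u^k,\qquad \log\rho(u)=-\tfrac12\sigma_f^2u^2+O(|u|^3),$$

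$$\|\Pi_u-\Pi_0\|\le C|u|,\qquad \|\Delta_u^k\|\le C(1-c)^k,\qquad \|\Delta_u^k1\|\le C|u|(1-c)^k.$$

The constants come from resolvent bounds and Cauchy estimates, so they depend only on $K$. Esseen's smoothing inequality now gives (3.5). We also get $\|R_u^k\|\le Ce^{-cku^2}$ for real $|u|\le c$.

Let $B_j=\{\|\Gamma_j\|\ge r/2\}$. Use the Markov property at the midpoint, with the operator bound on the half not involved in $B_j$ and the tail bound on the other half. This gives

$$\big|E_Q[e^{\mathrm iu\sum f_i};B_j]\big|\le Ce^{-cnu^2}e^{-cr^2},\qquad |u|\le c,\quad j=1,2.$$

Esseen's concentration inequality [Petrov (1995), Chapter 1] states that $\mu(I)\le C(|I|+1)\int_{-c}^c|\hat\mu(u)|\,du$ for every finite positive measure $\mu$ and every interval $I$. Applying it to the law of $\sum f_i$ restricted to $B_j$ proves (3.7). □

REMARK 3. For dependent data we have treated only bounded estimating functions, fixed dimension and uniformly ergodic chains. Autoregressions with unbounded innovations are not covered. We have also not tried to make the constants in Theorems 3.1 and 3.2 explicit.

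3.3. *Comparison of resampling schemes.* Other schemes already fail for a binomial proportion, where exponential weights give (1.3) for all $\log(1/\alpha)=o(n)$. In this section constants may depend on the scheme.

THEOREM 3.3. *Let the $Z_i$ be i.i.d. Bernoulli($\theta$), with $\theta=1/3$ or $\theta=2/3$. Let the p-value $U$ and the integer $k$ be given by one of the following.*

(a) *$U=\mathbf P_B[\sum w_i(Z_i-\theta)\le0]$. The weights are i.i.d., nonnegative, nondegenerate and not exponential, with mean one and a moment generating function that is finite near zero. Here $k\ge2$ is the least integer with $Ew_1^k\ne k!$.*

(b) *$U$ is as in* (a), *but with Efron's multinomial weights, and $k=3$.*

(c) *$U$ is the one-sided bootstrap-$t$ p-value, and $k=4$.*

*If $n^{1-2/k}\ll\log(1/\alpha)\ll n$, then $P[U\le\alpha]/\alpha$ tends to $0$ or to $\infty$. If $k$ is odd, it tends to $\infty$ for one of the two values of $\theta$.*

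PROOF. Let $d=\bar Z-\theta$ and $\sigma^2=\theta(1-\theta)$. Let $\mathrm{kl}(x,y)$ be the Kullback–Leibler divergence of Bernoulli($x$) from Bernoulli($y$), and put $I_0(d)=\mathrm{kl}(\theta+d,\theta)$.

In each case $U$ is a tail probability of a sum of independent variables; in (b) and (c) the sum is binomial. Let $nI(d)$ be its Chernoff exponent. Tilting the sum so that its mean is at the threshold, and applying the Berry–Esseen theorem, gives

$$U\asymp\frac{e^{-nI(d)}}{1+dn^{1/2}},\qquad P[\bar Z-\theta\ge u]\asymp\frac{e^{-nI_0(u)}}{1+un^{1/2}},\qquad 0\le d,u\le c.\tag{3.19}$$

Also $U\ge1/3$ for $-c\le d\le0$ and large $n$. On $[0,c]$ the function $I$ is increasing and of order $d^2$. We claim that

$$I(d)-I_0(d)\sim\kappa d^k\qquad\text{as }d\downarrow0,\text{ for some }\kappa\ne0.\tag{3.20}$$

In case (a), let $\mathsf K(s)=\log Ee^{-sw_1}$. Then $I(d)=\max_t\{-n^{-1}\sum\mathsf K(t(Z_i-\theta))\}$. The same formula with $-\log(1+s)$ in place of $\mathsf K(s)$ gives $I_0(d)$. If $k=2$, then $I(d)\sim I_0(d)/\mathrm{Var}(w_1)$ and $\mathrm{Var}(w_1)\ne1$.

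If $k\ge3$, both maximizers are asymptotic to $d/\sigma^2$, and

$$\mathsf K(s)+\log(1+s)\sim(Ew_1^k-k!)(-s)^k/k!.$$

The difference of the two maxima lies between the differences of the two objective functions at the two maximizers. So (3.20) holds with

$$\kappa=(-1)^{k+1}\frac{(Ew_1^k-k!)\,E(Z_1-\theta)^k}{k!\,\sigma^{2k}}.$$

This is nonzero, and for odd $k$ it has opposite signs at the two values of $\theta$.

In case (b), $I(d)=\mathrm{kl}(\theta,\theta+d)$, and Taylor's formula gives $\kappa=(2\theta-1)/(6\sigma^4)$.

In case (c), the map $x\mapsto(x-y)/\{x(1-x)\}^{1/2}$ is increasing. Let $\mathcal J(y,s)=\mathrm{kl}(x,y)$, where $x$ is the point at which this map equals $s$. The function $\mathcal J$ is analytic, and

$$\mathcal J(y,s)=\frac{s^2}2+\frac{1-2y}{3\{y(1-y)\}^{1/2}}\,s^3+O(s^4).$$

At the observed value $s\sim d/\sigma$ we have $I_0(d)=\mathcal J(\theta,s)$ and $I(d)=\mathcal J(\theta+d,s)$. The coefficient of $s^3$ has a negative derivative in $y$, so (3.20) holds with $k=4$.

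By (3.19), the event $\{U\le\alpha,\ |d|\le c\}$ lies between two events $\{d_j\le d\le c\}$, $j=1,2$. Here $d_j\asymp z/n^{1/2}$ and $e^{-nI(d_j)}/(1+d_jn^{1/2})\asymp\alpha$. By (3.19) and (3.20), their probabilities are of order

$$\alpha\exp\{\kappa nd_j^k(1+o(1))\}.$$

Since $nd_j^k\to\infty$ and $P[|d|>c]=o(\alpha)$, the theorem follows. □

3.4. *Moments and dimension.* The exponent $1-2/q$ in Corollary 3.1 cannot be improved by any nonrandomized method that ignores the order of the observations. Some restriction on the method is needed, since rejecting at random with probability $\alpha$ is always exact. The restriction on $p$ is sharp for the percentile limit.

THEOREM 3.4. (a) *Let $q>2$, and let $\mathcal P_q$ be the set of laws with mean zero, variance in $[1,2]$ and $q$th absolute moment at most $2$. Suppose that $\log(1/\alpha)/n^{1-2/q}\to\infty$. Then there are no permutation invariant rejection regions $\mathcal R_n\subset\mathbb R^n$ for which $P^n(\mathcal R_n)/\alpha$ stays bounded away from $0$ and $\infty$ uniformly over $P\in\mathcal P_q$.*

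(b) *Let $\alpha\to0$, $z=o(n^{1/2})$, $p\le n$ and $pz/n^{1/2}\ge c_0>0$. There are i.i.d. estimating functions satisfying SM and IM, with uniformly bounded $F_i$, for which $\liminf P[U\le\alpha]/\alpha>1$.*

PROOF. (a) Suppose that such regions exist. Let $P_0$ be uniform on $\{-1,1\}$ and let $S=\sum Z_i$. The set $\mathcal R_n\cap\{-1,1\}^n$ is a union of level sets of $S$. Each nonempty level set satisfies

$$P_0^n[S=s]\ge(n+1)^{-1}e^{-s^2/n}.$$

Since $P_0^n(\mathcal R_n)=O(\alpha)$ and $\log(1/\alpha)\gg\log n$, for large $n$ we have $|S|\ge s_n=\{n\log(1/\alpha)/2\}^{1/2}$ on this union. By symmetry, we may suppose that $S>0$ on at least half of its probability.

Let $P_1$ put mass $1/n$ at $-n^{1/q}$. Let it put the remaining mass on $\{-1,1\}$, with conditional mean $\mu=n^{1/q}/(n-1)$. Then $P_1\in\mathcal P_q$. On $\{-1,1\}^n$, the likelihood ratio of $P_1^n$ to $P_0^n$ is

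$$(1-1/n)^n\prod(1+\mu Z_i)\ge\tfrac14\exp(\mu S-n\mu^2).$$

Here $n\mu^2\to0$ and $\mu s_n\to\infty$. So $P_1^n(\mathcal R_n)/P_0^n(\mathcal R_n)\to\infty$, a contradiction.

(b) The assumptions force $d=p-1\to\infty$. Let $(\eta_i,\mathbf u_i)$ be uniform on $\{-1,1\}\times\{-1,1\}^d$. For $\beta=(\beta_1,\mu)$ put

$$\phi_i(\beta)=(\eta_i+\|\mu\|^2-\beta_1,\ \mathbf u_i-\mu).$$

Then $\beta_0=0$. For the first coordinate, SM and IM hold with $H_i=2I$, and $F_i$ is bounded. With $v_i=w_i/\sum_jw_j$,

$$\hat\theta(w)=\sum v_i\eta_i+\Big\|\sum v_i\mathbf u_i\Big\|^2.$$

Given $w$ and $\eta$, the second term has mean $d\sum v_i^2\ge d/n$ and variance at most $2d(\sum v_i^2)^2$. It is therefore at least $\delta=d/(2n)$, except with probability at most $8/d$.

Let $U_0=\mathbf P_B[\sum v_i\eta_i\le0]$. By Markov's inequality, with probability at least $1-8d^{-1/2}$ given $\eta$,

$$U\le\mathbf P_B\Big[\sum v_i\eta_i\le-\delta\Big]+d^{-1/2}U_0.$$

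Let $j$ be the number of positive $\eta_i$. The relation between the beta and binomial laws, followed by a bound on the binomial likelihood ratio, gives

$$\mathbf P_B\Big[\sum v_i\eta_i\le-\delta\Big]=P\big[\mathrm{Bin}(n-1,\tfrac{1-\delta}2)\ge j\big]\le e^{-\delta(2j-n)}U_0.$$

By the binomial tail estimate used in (3.19), $U_0\le2\alpha$ implies $2j-n\ge zn^{1/2}/2$ for large $n$. Put $\gamma=\min(2,e^{c_0/5})>1$. On $\{U_0\le\gamma\alpha\}$ we then have $U\le\alpha$ with conditional probability $1-o(1)$. Finally, Theorem 3.1 for the mean of the $\eta_i$ gives $P[U_0\le\gamma\alpha]=\gamma\alpha(1+o(1))$. □
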